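\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,mathtools,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pdeg}{pdeg}

\title[On regular Fano varieties over imperfect fields]
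{On the unboundedness of regular Fano varieties\\ over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the boundedness theorem of Koll\'ar, Miyaoka and Mori fails
for regular Fano varieties in every characteristic $p>0$: in each dimension
$n\ge\max(2,p-1)$, their anticanonical degrees, geometric multiplicities and
irregularities are unbounded, already in Picard number one.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this article is the boundedness problem for Fano varieties
over arbitrary fields. In characteristic zero, the smooth Fano varieties of
a given dimension form a bounded family, by the theorem of Koll\'ar, Miyaoka
and Mori~\cite{KMM}. In particular, this bounds the generic fibres of all
Mori fibre spaces with smooth total space and given relative dimension, no
matter how large the base is.

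In characteristic $p>0$, such a generic fibre is a regular Fano variety over
an imperfect field. It need not be smooth, and it may even be geometrically
non-reduced, as for the wild conic bundles of Mori and Saito~\cite{MS}; we
refer to \cite{FS,JW,PW,Sc10,Ta18} for the general theory. Following
Schr\"oer's work on weak del Pezzo surfaces~\cite{Sc07}, Maddock~\cite{Ma}
found regular del Pezzo surfaces of irregularity one in characteristic two.
Concerning boundedness, Tanaka~\cite{Ta24} proved that the geometrically
integral regular del Pezzo surfaces form a bounded family, and Bernasconi
and Martin~\cite{BM} extended this to singular surfaces. For arbitrary
regular del Pezzo surfaces, Tanaka gave a bound on the degree that depends on
the degree of imperfection of the ground field. This leads to the question
whether regular Fano varieties are bounded in terms of their dimension and
characteristic alone.

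We answer this in the negative, in every positive characteristic. By a
\emph{regular Fano variety} over a field $k$ we mean a regular projective
$k$-scheme $X$ with $H^0(X,\OO_X)=k$ whose dualizing sheaf is anti-ample.
Its \emph{irregularity} is $h^1(X,\OO_X)$, and its \emph{geometric
multiplicity} $\mult(X)$ is the length of the local ring at the generic
point of~$X_{\bar k}$. Dimensions and intersection numbers are taken
over~$k$. We write $\pdeg(k)=\log_p[k:k^p]$ and set
\[
 e \ := \ \begin{cases} 1, & p\ge3,\\ 2, & p=2.\end{cases}
\]

\begin{mainthm}\label{thm:main}
Let $k$ be any field of characteristic $p>0$ and let $n\ge\max(2,p-1)$. For
every integer $r$ with $e(n+1)\le r\le\pdeg(k)$, there is an $n$-dimensional
regular Fano variety $X_r$ over $k$ of Picard number one with
\[
 ((X_r)_{\bar k})_{\mathrm{red}}\cong\PP^n_{\bar k},
 \qquad
 \mult(X_r)=p^{r-e},
 \qquad
 (-K_{X_r})^n=p^{r-e}\bigl(n+1-e(p-1)\bigr)^n.
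\]
Each $X_{r+1}$ is an $\alpha_p$-torsor over $X_r$. If $\pdeg(k)$ is
infinite, then also the irregularities of the $X_r$ are unbounded.
\end{mainthm}

Thus boundedness fails over each single field of infinite degree of
imperfection, and likewise for generic fibres of Mori fibre spaces with
smooth total space, see Remark~\ref{rem:mfs}. It fails even up to birational
equivalence, because $\mult(X)$ depends only on the function field and is at
most the degree of any projective model. The range of dimensions is optimal
for unbounded multiplicity among the varieties with smooth
$(X_{\bar k})_{\mathrm{red}}$, see Proposition~\ref{prop:sharp}. We do not
decide whether it is optimal without this restriction.

Our varieties are quotients of a projective space $\PP^n_L$, where $L/k$ is
purely inseparable, by the derivations $x_0D_0+\dots+x_nD_n$. Here the $x_i$
are the homogeneous coordinates and the $D_i$ are derivations of $L$; for
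$p=2$ we use two such families. Quotients by foliations~\cite{Ek} were used
to produce regular del Pezzo surfaces in~\cite{Ma}, and twisting by
infinitesimal torsors appears in~\cite{Sc07}. For commuting $D_i$, the
family of subgroups by which we divide is the one of
Moret-Bailly~\cite{MB}. Our point is to let the $D_i$ \emph{not} commute.
The canonical class of the quotient only sees the linear span of the $D_i$,
whereas its field of constants sees the whole restricted Lie algebra they
generate. The relation $(x_0D_0+\dots+x_nD_n)^p=0$, which is needed to form
the quotient, still allows this Lie algebra to be arbitrarily large.

Section~\ref{sec:basics} collects what we need on group schemes of height
one and sets up the quotient construction. In Section~\ref{sec:general} we
prove two general statements about it: Proposition~\ref{prop:quot} computes
the basic invariants, and Proposition~\ref{prop:irreg} bounds the
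irregularity from below. Theorem~\ref{thm:main} is proven in
Section~\ref{sec:proof}. Section~\ref{sec:data} gives the numerical data in
dimension two and discusses optimality.

\section{Background on group schemes of height one}\label{sec:basics}

Let $S$ be a noetherian scheme of characteristic $p$ and let $\fg$ be a
restricted Lie algebra over $\OO_S$ that is locally free of rank $r$. We
write $u(\fg)$ for its restricted enveloping algebra. The associated
\emph{group scheme of height one} is $G(\fg):=\Spec u(\fg)^\vee$.

\begin{remark}\label{rem:height1}
See \cite[II, \S7]{DG} and \cite[Exp.~$\mathrm{VII}_A$]{SGA3}. The group
scheme $G=G(\fg)$ has the following properties.
\begin{enumerate}
\item Its formation commutes with base change. Locally on $S$, we have
$\OO_G\cong\OO_S[z_1,\dots,z_r]/\langle z_1^p,\dots,z_r^p\rangle$, where the
$z_i$ generate the augmentation ideal $I$, and $I/I^2=\fg^\vee$ holds. In
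particular, $G$ has order $p^r$.
\item A subbundle of $\fg$ that is closed under the bracket and the $p$-map
defines a closed subgroup. Short exact sequences of such Lie algebras give
short exact sequences of group schemes.
\item A function on a $G$-scheme is invariant if and only if it is
annihilated by $\fg$.
\item If $\fg=\OO_S^r$ with zero bracket and zero $p$-map, then
$G=\alpha_p^r$.
\end{enumerate}
\end{remark}

\begin{remark}\label{rem:quotients}
See \cite[Exp.~V, Thm.~4.1]{SGA3}. Let a finite locally free $S$-group
scheme $H$ act freely on a scheme $P$ that is affine over $S$. Then
$P/H:=\Spec\OO_P^H$ represents the fppf quotient. The map $P\to P/H$ is
finite and locally free, its degree is the order of $H$, and
$H\times_SP\cong P\times_{P/H}P$ holds.
\end{remark}

Now let $\fg$ be a restricted Lie algebra of dimension $r$ over a field $k$.
By a \emph{$\fg$-field} we mean a field extension $L/k$ together with the
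structure of a $G(\fg)$-torsor on $\Spec L$. We then have $[L:k]=p^r$, and
$\fg$ acts on $L$ by derivations with common kernel $k$. In particular,
$L^p\subseteq k$ holds.

\begin{lemma}\label{lem:fields}
Let $0\to\fz\to\fg'\to\fg\to0$ be an exact sequence of finite-dimensional
restricted Lie algebras over $k$, where $\fz$ is central, one-dimensional
and has zero $p$-map. If $\dim\fg'\le\pdeg(k)$ holds, then every $\fg$-field
$L$ is the field of $\fz$-invariants of some $\fg'$-field $L'$.
\end{lemma}

\begin{proof}
We use fppf cohomology. The sequence $0\to\alpha_p\to\GG_a\to\GG_a\to0$
gives $H^1(E,\alpha_p)=E/E^p$ and $H^2(E,\alpha_p)=0$ for every field
extension $E$ of $k$. By the cohomology sequence of a central extension
\cite[IV.4.2]{Gi}, the torsor $\Spec L$ lifts to a $G(\fg')$-torsor $P$. As
an $\alpha_p$-torsor over $L$, it is of the form
\[
 P \ = \ \Spec L[t]/\langle t^p-c\rangle,\qquad c\in L.
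\]
Twisting $P$ by the $\alpha_p$-torsor over $k$ defined by $c_0\in k$ gives
another lift, with $c$ replaced by $c+c_0$. We have
$[L^p:k^p]=[L:k]<[k:k^p]$, so we can choose $c_0\in k\setminus L^p$. Then
one of $c$ and $c+c_0$ is not a $p$-th power in $L$. The corresponding lift
is the spectrum of a field.
\end{proof}

\begin{construction}\label{constr:quot}
The input consists of a restricted Lie algebra $\fg$ of dimension $r$ over
$k$, a $\fg$-field $L$, a smooth, geometrically connected, projective
$k$-scheme $Y$ of dimension $n$, and a subbundle
\[
 \fh \ \subseteq \ \fg\otimes_k\OO_Y
\]
of rank $s$ that is closed under the bracket and the $p$-map. We assume that
$\fh$ is \emph{generating}, meaning that there is no proper restricted Lie
subalgebra $\fg_0\subset\fg$ with $\fh\subseteq\fg_0\otimes_k\OO_Y$. The
$Y$-group scheme $H:=G(\fh)$ is a closed subgroup of $G(\fg)\times_kY$.
Hence it acts freely on the torsor $Y_L\to Y$. We set
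\[
 X \ := \ X(\fg,L,\fh) \ := \ Y_L/H.
\]
The projection $Y_L\to Y$ factors into morphisms $\pi\colon Y_L\to X$ and
$\varphi\colon X\to Y$.
\end{construction}

\section{Canonical class and irregularity}\label{sec:general}

The two results of this section carry the geometric part of the proof of
Theorem~\ref{thm:main}. By the first one, ampleness of $-K_X$ depends only
on the vector bundle $\fh$, while the degree grows with $\fg$. The second
one turns central extensions of $\fg$ into classes in $H^1(X,\OO_X)$.

\begin{proposition}\label{prop:quot}
For $X=X(\fg,L,\fh)$ as in Construction~\ref{constr:quot}, the following
statements hold.
\begin{enumerate}
\item The scheme $X$ is integral, regular and projective of dimension $n$,
and we have $H^0(X,\OO_X)=k$.
\item We have $(X_{\bar k})_{\mathrm{red}}\cong Y_{\bar k}$ and
$\mult(X)=p^{r-s}$. The Picard numbers of $X$ and $Y$ coincide.
\item Set $A:=\omega_Y^{-1}\otimes(\det\fh)^{\otimes(p-1)}$. Then we have
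\[
 \pi^*\omega_X^{-1} \ \cong \ A_L,
 \qquad\qquad
 (-K_X)^n \ = \ p^{r-s}A^n.
\]
In particular, $X$ is Fano if and only if $A$ is ample.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove~(1). The scheme $Y_L$ is integral and regular, because it is smooth
and geometrically connected over the field $L$. By
Remark~\ref{rem:quotients}, the map $\pi$ is finite and faithfully flat.
Thus $X$ is integral and regular, see \cite[Thm.~23.7]{Mat}. Since $\varphi$
is finite and surjective, $X$ is projective of dimension $n$. A global
function on $X$ is an element $f\in H^0(Y_L,\OO_{Y_L})=L$ annihilated by
$\fh$. The kernel $\fg_f$ of the $k$-linear map
\[
 \fg \ \to \ L,\qquad D \ \mapsto \ D(f)
\]
is a restricted Lie subalgebra. Tensoring this map with $\OO_Y$, we see that
$\fh\subseteq\fg_f\otimes_k\OO_Y$ holds. As $\fh$ is generating, we obtain
$\fg_f=\fg$ and hence $f\in k$.

We prove~(2). The maps $\varphi\circ\pi$ and $\pi$ are finite and faithfully
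flat of degrees $p^r$ and $p^s$. Therefore $\varphi$ is finite and flat of
degree $p^{r-s}$. It is a universal homeomorphism, because $L/k$ is purely
inseparable. The embedding $L\subseteq\bar k$ gives a section of
$(\varphi\circ\pi)_{\bar k}$ and hence a section of $\varphi_{\bar k}$. The
latter is a surjective closed embedding of the reduced scheme $Y_{\bar k}$,
so it identifies $Y_{\bar k}$ with $(X_{\bar k})_{\mathrm{red}}$. The local
ring at the generic point of $X_{\bar k}$ thus has residue field
$\bar k(Y)$, and it has dimension $p^{r-s}$ over this field. Hence its
length is $p^{r-s}$. Finally, $L^p\subseteq k$ gives
$\OO_X^p\subseteq\OO_Y\subseteq\OO_X$. So the Frobenius maps of $X$ and $Y$
factor through $\varphi$, and $\varphi^*$ induces an isomorphism
$\Pic(Y)_\QQ\cong\Pic(X)_\QQ$, compatible with numerical equivalence.

We prove~(3). The first formula is the usual one for the quotient by a
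foliation, compare~\cite{Ek}; we give a proof that works over any field.
Duality for the finite flat map $\pi$, together with
$\Hom_k(L,k)\cong L$, yields
\[
 (\omega_Y)_L \ \cong \ \omega_{Y_L/k} \ \cong \
 \pi^*\omega_X\otimes\omega_\pi.
\]
The relative dualizing sheaf commutes with flat base change. We pull $\pi$
back along itself and use $Y_L\times_XY_L\cong H\times_YY_L$. Restriction to
the diagonal shows that $\omega_\pi$ is the pullback to $Y_L$ of
\[
 \omega_{H/Y}/I\omega_{H/Y} \ = \ \OO_H^\vee/I\OO_H^\vee
 \ = \ \mathrm{Ann}(I)^\vee,
\]
where $I\subseteq\OO_H$ is the augmentation ideal. In the coordinates of
Remark~\ref{rem:height1}~(1), the annihilator of $I$ is generated by
$(z_1\cdots z_s)^{p-1}$. It is the top degree part of the symmetric algebra
of $\fh^\vee$ modulo $p$-th powers, which is
$(\det\fh^\vee)^{\otimes(p-1)}$. We conclude
$\omega_\pi\cong(\det\fh)^{\otimes(p-1)}_L$ and
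$\pi^*\omega_X^{-1}\cong A_L$. Taken over $k$, the top self-intersection
number of $A_L$ is $[L:k]A^n=p^rA^n$. Dividing by $\deg\pi=p^s$ gives the
second formula. Ampleness can be tested after pulling back along the finite
surjective maps $\pi$ and $\varphi\circ\pi$.
\end{proof}

\begin{proposition}\label{prop:irreg}
Let $X'=X(\fg',L',\fh')$ be as in Construction~\ref{constr:quot}, and let
$\fz\subseteq\fg'$ be a central subspace of dimension $d$ with zero $p$-map.
Set $\fg:=\fg'/\fz$ and let $L\subseteq L'$ be the field of
$\fz$-invariants. Assume that $\fh'$ maps isomorphically onto a subbundle
$\fh\subseteq\fg\otimes_k\OO_Y$. Then $X'$ is an $\alpha_p^d$-torsor over
$X:=X(\fg,L,\fh)$, and we have
\[
 h^1(X,\OO_X) \ \ge \ d.
\]
\end{proposition}

\begin{proof}
Note that $L$ is a $\fg$-field and that $\fh$ is generating, so $X$ is
defined. Set $Z:=G(\fz)\cong\alpha_p^d$ and $H':=G(\fh')$. By assumption,
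$(\fz\otimes_k\OO_Y)\oplus\fh'$ is a subbundle of $\fg'\otimes_k\OO_Y$. Thus
$Z\times_kH'$ is a closed subgroup of $G(\fg')\times_kY$ and acts freely
on~$Y_{L'}$. Dividing first by $Z$, we see that the quotient is $X$.
Dividing first by $H'$, we see that $X'\to X$ is a $Z$-torsor.

Every $\lambda\in\Hom(Z,\alpha_p)\cong k^d$ gives an $\alpha_p$-torsor
$X_\lambda\to X$ by pushout. Extending its structure group to $\GG_a$, we
obtain a $k$-linear map
\[
 \Hom(Z,\alpha_p) \ \to \ H^1(X,\OO_X).
\]
We show that it is injective. Suppose that $\lambda\ne0$ lies in the kernel.
Because of $H^0(X,\OO_X)=k$, there is an exact sequence
\[
 0 \ \to \ k/k^p \ \to \ H^1(X,\alpha_p) \ \to \ H^1(X,\OO_X).
\]
Hence $X_\lambda\cong X\times_k\Spec k[t]/\langle t^p-c\rangle$ holds for
some $c\in k$, and the global functions on $X_\lambda$ form a space of
dimension $p$. On the other hand, $\lambda$ is an epimorphism, so
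$X'\to X_\lambda$ is faithfully flat. This contradicts $H^0(X',\OO_{X'})=k$,
which holds by Proposition~\ref{prop:quot}~(1).
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We apply Construction~\ref{constr:quot} to $Y=\PP^n_k$ and
$\fh\cong\OO(-1)^{e}$. The Lie algebras will be quotients of the universal
one that contains such a bundle with zero bracket and zero $p$-map.

\begin{setting}\label{set:universal}
Let $n\ge2$ and let $e$ be as in the introduction. Consider the free
restricted Lie algebra over $k$ on generators $D_{ij}$ of degree one, where
$0\le i\le n$ and $1\le j\le e$. After extending scalars to
$k[x_0,\dots,x_n]$, we can form
\[
 D_j(x) \ := \ x_0D_{0j}+\dots+x_nD_{nj}.
\]
Let $\ff$ be the quotient of the free algebra by the restricted ideal
generated by the coefficients of the following polynomials in $x$:
\[
 D_1(x)^{[p]}\quad\text{if }p\ge3,
 \qquad\qquad
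 D_1(x)^{[2]},\ D_2(x)^{[2]},\ [D_1(x),D_2(x)]\quad\text{if }p=2.
\]
These coefficients are homogeneous of degree $p$ in the generators. Thus we
have a grading with finite-dimensional components,
\[
 \ff \ = \ \bigoplus_{m\ge1}\ff_m,
 \qquad\qquad
 d_m \ := \ \dim\ff_m,
\]
and the $D_{ij}$ form a basis of $\ff_1$. The graded algebra $U:=u(\ff)$ is
the associative algebra with the same generators and relations, the $p$-map
being read as the $p$-th power. We write $h_U(t)$ for its Hilbert series.
\end{setting}

\begin{lemma}\label{lem:growth}
In Setting~\ref{set:universal}, the radius of convergence of $h_U(t)$ is
less than one.
\end{lemma}

\begin{proof}
\emph{Case $p\ge3$.} We write $D_i$ for $D_{i1}$ and construct a large
$U$-module. Let $R$ be the free associative $k$-algebra on symbols $c_{il}$
with $0\le i<l\le n$, and set $c_{li}:=-c_{il}$ and $c_{ii}:=0$. Denote by
$\varepsilon_0,\dots,\varepsilon_n$ the standard basis of $R^{n+1}$. On
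$R\oplus R^{n+1}$ we define operators
\[
 D_i(a;\,b_0,\dots,b_n) \ := \
 \Bigl(\,\sum_{l}c_{il}b_l\,;\ a\varepsilon_i\Bigr).
\]
They satisfy $D_iD_l(a;0)=(c_{il}a;0)$. For $D(x)=\sum_ix_iD_i$, this gives
\[
 D(x)^2(a;0) \ = \ \Bigl(\,\sum_{i,l}x_ix_lc_{il}a\,;\ 0\Bigr) \ = \ 0.
\]
Moreover, $D(x)$ maps the second summand into the first one. Hence
$D(x)^3=0$ holds identically in $x$. Because of $p\ge3$, the operators define
a $U$-module. Applying a product of $m$ factors $D_iD_l$ with $i<l$ to
$(1;0)$ yields the corresponding word in the $c_{il}$. So these products are
linearly independent in $U$, and we obtain
\[
 \dim U_{2m} \ \ge \ \binom{n+1}{2}^m \ \ge \ 3^m.
\]

\smallskip
\noindent\emph{Case $p=2$.} With two further variables $y_1,y_2$, the
relations of $U$ are precisely the coefficients of
\[
 \Bigl(\,\sum_{i,j}x_iy_jD_{ij}\Bigr)^2.
\]
Let $S=k[x_iy_j]$ be the homogeneous coordinate ring of the Segre variety
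$\PP^n\times\PP^1$, and regard the $D_{ij}$ as the basis of $S_1^\vee$ dual
to the $x_iy_j$. Then the above coefficients span the image of the map
$S_2^\vee\to S_1^\vee\otimes S_1^\vee$ dual to the multiplication. In other
words, $U$ is the quadratic dual of $S$. The algebra $S$ is Koszul, since the
$2\times2$ minors form a quadratic Gr\"obner basis of its ideal. This implies
$h_U(t)h_S(-t)=1$; see \cite[Ch.~2 and~4]{PP} for both facts. From
\[
 h_S(t) \ = \ \sum_{m\ge0}(m+1)\binom{m+n}{n}t^m
 \ = \ \frac{1+nt}{(1-t)^{n+2}}
\]
we infer $h_U(t)=(1+t)^{n+2}/(1-nt)$. The radius of convergence is $1/n<1$.
\end{proof}

\begin{lemma}\label{lem:width}
In Setting~\ref{set:universal}, the sequence $(d_m)$ is unbounded. In
particular, $\ff$ is infinite-dimensional.
\end{lemma}

\begin{proof}
The Poincar\'e--Birkhoff--Witt theorem for restricted Lie algebras gives
\[
 h_U(t) \ = \ \prod_{m\ge1}\bigl(1+t^m+\dots+t^{(p-1)m}\bigr)^{d_m}.
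\]
If $d_m\le d$ held for all $m$, then this series would be dominated
coefficientwise by $\prod_m(1-t^m)^{-d}$. The latter converges for $|t|<1$,
contradicting Lemma~\ref{lem:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work in Setting~\ref{set:universal}. By Lemma~\ref{lem:width}, we can
refine the filtration of $\ff$ by the subspaces $\ff_{\ge m}$ to an infinite
chain of subspaces
\[
 \ff \ = \ \fa_0 \ \supset \ \fa_1 \ \supset \ \fa_2 \ \supset \ \cdots,
 \qquad\qquad
 \dim\ff/\fa_r \ = \ r.
\]
Both $[\ff,\ff_{\ge m}]$ and the image of $\ff_{\ge m}$ under the $p$-map
lie in $\ff_{\ge m+1}$. Consequently, every $\fa_r$ is a restricted ideal.
Moreover, for $\fg_r:=\ff/\fa_r$, the kernel of $\fg_{r+1}\to\fg_r$ is
central and has zero $p$-map. Starting with $L_0:=k$,
Lemma~\ref{lem:fields} provides $\fg_r$-fields $L_r$ for all integers
$r\le\pdeg(k)$, each one being the field of invariants of this kernel in the
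next one.

Now let $r\ge d_1=e(n+1)$. Then $\ff_1$ embeds into $\fg_r$. On $Y=\PP^n_k$
with homogeneous coordinates $x_0,\dots,x_n$, the $D_j(x)$ define a map
\[
 \OO_Y(-1)^e \ \to \ \ff_1\otimes_k\OO_Y \ \subseteq \ \fg_r\otimes_k\OO_Y.
\]
It is a direct sum of $e$ copies of the tautological embedding, so its image
$\fh_r$ is a subbundle. By the relations of $\ff$, the bracket and the
$p$-map vanish on the local generators $D_j(x)/x_i$ of $\fh_r$, and hence on
all of $\fh_r$. The fibres of $\fh_r$ at the coordinate points contain all
the $D_{ij}$, so $\fh_r$ is generating. Thus Construction~\ref{constr:quot}
applies, and we set
\[
 X_r \ := \ X(\fg_r,L_r,\fh_r).
\]
The line bundle $A$ of Proposition~\ref{prop:quot} is
\[
 A \ = \ \OO_Y\bigl(n+1-e(p-1)\bigr).
\]
Its degree is $n+2-p$ for odd $p$ and $n-1$ for $p=2$. Because of
$n\ge\max(2,p-1)$, it is ample. Proposition~\ref{prop:quot} now shows that
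$X_r$ is a regular Fano variety of Picard number one with the asserted
reduced geometric fibre, multiplicity and degree. By
Proposition~\ref{prop:irreg}, the variety $X_{r+1}$ is an $\alpha_p$-torsor
over $X_r$.

Finally, let $\pdeg(k)$ be infinite. For $m\ge2$, set
$r:=d_1+\dots+d_{m-1}$. The kernel of $\fg_{r+d_m}\to\fg_r$ is
$\ff_{\ge m}/\ff_{\ge m+1}$, which is central and has zero $p$-map.
Proposition~\ref{prop:irreg} gives $h^1(X_r,\OO_{X_r})\ge d_m$. By
Lemma~\ref{lem:width}, these numbers are unbounded.
\end{proof}

\section{Numerical data and optimality}\label{sec:data}

In dimension two, the irregularity of every member of the series can be
computed.

\begin{proposition}\label{prop:surfaces}
For $n=2$, the regular del Pezzo surfaces $X_r$ constructed in
Section~\ref{sec:proof} have the following invariants.
\begin{center}
\begin{tabular}{ccccc}
\toprule
$p$ & $r$ & $\mult(X_r)$ & $K_{X_r}^2$ & $h^1(X_r,\OO_{X_r})$\\
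\midrule
$2$ & $\ge6$ & $2^{r-2}$ & $2^{r-2}$ & $2^{r-4}+1$\\
$3$ & $\ge3$ & $3^{r-1}$ & $3^{r-1}$ & $3^{r-2}+1$\\
\bottomrule
\end{tabular}
\end{center}
\end{proposition}

\begin{proof}
Only the last column needs a proof. Serre duality gives
$h^2(X_r,\OO_{X_r})=0$, so the irregularity equals $1-\chi(\OO_{X_r})$. The
structure sheaf of an $\alpha_p$-torsor is an iterated extension of $p$
copies of the structure sheaf of the base. Hence
$\chi(\OO_{X_{r+1}})=p\,\chi(\OO_{X_r})$ holds, and it suffices to treat
$r=3e$. Here $G(\fg_r)=\alpha_p^r$. Thus, over $\bar k$, the scheme $X_r$ is
the Frobenius kernel of the vector bundle
$(\fg_r\otimes\OO)/\fh_r\cong T_{\PP^2}(-1)^e$. Its structure sheaf is the
symmetric algebra of $\Omega(1)^e$ modulo $p$-th powers.

For $p=3$, the graded pieces are $\OO$, $\Omega(1)$, $S^2(\Omega(1))$,
$\Omega$ and $\OO(-2)$. Their Euler characteristics are $1,0,-3,-1,0$, with
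sum $-3$. For $p=2$, write $h$ for the class of $\OO(1)$ in the Grothendieck
group. Then $\Omega(1)$ has class $3-h$, and the structure sheaf has class
\[
 (4-h+h^{-1})^2 \ = \ 14-8h+h^2+8h^{-1}+h^{-2}.
\]
Its Euler characteristic is $14-24+6=-4$.
\end{proof}

We turn to the range of dimensions. The following is a direct consequence of
the base change formula for the canonical class due to Tanaka~\cite{Ta18}
and Patakfalvi and Waldron~\cite{PW}.

\begin{proposition}\label{prop:sharp}
Consider the $n$-dimensional regular Fano varieties $X$ over fields of
characteristic $p$ for which the normalization of
$(X_{\bar k})_{\mathrm{red}}$ is smooth. Their geometric multiplicities are
unbounded if and only if $n\ge\max(2,p-1)$ holds.
\end{proposition}

\begin{proof}
One implication is Theorem~\ref{thm:main}. Regular Fano curves are plane
conics and have multiplicity at most two. It remains to show that
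$\mult(X)>1$ forces $n\ge p-1$. Let $Y$ be the normalization in question and
$\nu\colon Y\to X$ the natural map. We may assume $k$ finitely generated.
Since $X$ is not geometrically normal, \cite[Thm.~1.1]{PW} and
\cite[Thm.~1.1]{Ta18} give a non-zero effective integral divisor $C$ on $Y$
with
\[
 -K_Y \ \sim \ -\nu^*K_X+(p-1)C.
\]
Some extremal ray of the closed cone of curves of $Y$ is positive on $C$. As
$-\nu^*K_X$ is ample, this ray is $K_Y$-negative. By Mori's cone theorem
\cite[Thm.~1.24]{KM}, it contains a curve $\ell$ with
$-K_Y\cdot\ell\le n+1$. Both $-\nu^*K_X$ and $C$ are Cartier and positive
on~$\ell$. We conclude $1+(p-1)\le n+1$.
\end{proof}

We close by relating the series to earlier results.

\begin{remark}\label{rem:mfs}
Let $F$ be algebraically closed of characteristic $p$, and apply
Theorem~\ref{thm:main} to $k=F(t_1,\dots,t_r)$, which has $\pdeg(k)=r$.
Spreading out $X_r$ and shrinking the base, we obtain a Mori fibre space
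with smooth total space over an open subset of affine $r$-space. Its
relative dimension is $n$, and its geometric generic fibre has multiplicity
$p^{r-e}$. For $n=2$, this shows that the dependence on the degree of
imperfection in Tanaka's bound~\cite{Ta24} has to be at least exponential.
\end{remark}

\begin{remark}
The surfaces of Proposition~\ref{prop:surfaces} do not satisfy the
inequality $h^1(X,\OO_X)\ge(p^2-1)K_X^2/6$ from~\cite{Ma}. That inequality
comes from applying Riemann--Roch to an inseparable cover of degree $p$
whose field of constants has degree at most $p$ over $k$. For geometrically
non-reduced $X$, the field of constants of such a cover can be much larger.
For instance, if $p=3$, then $\PP^2_{L_r}\to X_r$ has degree three, whereas
$[L_r:k]=3^r$ holds.
\end{remark}

\end{document}
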